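\documentclass[a4paper,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\W}{\mathcal W}
\newcommand{\vol}{\operatorname{vol}}
\title{The complexity threshold for smooth realization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine how slowly the word complexity $p(n)$ of a subshift must grow to force the existence of smooth models. If $\sum n^{-2}\log p(n)$ converges, then every nonatomic ergodic measure defines a system isomorphic to a $C^\infty$ diffeomorphism of the four-torus with an invariant probability equivalent to volume. For every regular growth rate that makes the series diverge, we construct a system of at most that complexity which has no such model on any closed manifold.

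As an application, deterministic $[T,T^{-1}]$ systems over Brjuno rotations have smooth models for every ergodic $T$ of finite entropy, even when $T$ has none.
\end{abstract}
\maketitle

\section{Introduction}
We study the smooth realization problem, which goes back to von Neumann \cite{vN}: which ergodic transformations occur in differentiable dynamics? In this paper, a \emph{smooth model} of a measure-preserving system is an isomorphic system $(M,\nu,f)$, where $f$ is a $C^\infty$ diffeomorphism of a closed manifold and $\nu$ is an invariant probability equivalent to volume. We do not require the density of $\nu$ to be smooth. Some relation with volume must be imposed, because toral automorphisms with arbitrary invariant measures already realize all ergodic systems of finite entropy \cite{LT}.

For a long time the only known obstruction was that entropy must be finite \cite{Ku}. Katok and Thouvenot \cite{KT} introduced slow entropy in order to find obstructions for actions of $\Z^2$. For a single transformation, a recent preprint \cite{OAI} gives an ergodic system of zero entropy which is not isomorphic to any $C^\infty$ diffeomorphism preserving a smooth positive density. In the positive direction, the main source of models is the method of Anosov and Katok \cite{AK}. It realizes systems with very fast periodic approximations, whose parameters are chosen during the construction \cite{FK,FW}.

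It is thus natural to ask whether low complexity alone guarantees a smooth model, and how low it has to be. Our main results answer both questions. We write $p(n)$ for the number of words of length $n$ in a subshift over a finite alphabet.

\begin{maintheorem}\label{A}
Let $(X,T)$ be a subshift such that
\[
\sum_{n\geq1}\frac{\log p(n)}{n^2}<\infty .
\]
Then for every nonatomic ergodic measure $\mu$, the system $(X,\mu,T)$ has a smooth model on $\T^4$.
\end{maintheorem}

The condition cannot be weakened. By a \emph{gauge} we mean a function $b\colon\N\to(0,\infty)$ such that $b(n)/n$ is nonincreasing and $b(n)/\sqrt n$ is nondecreasing.

\begin{maintheorem}\label{B}
Let $b$ be a gauge with $\sum b(n)/n^2=\infty$. There are a subshift $(X,T)$ with $\log p(n)=O(b(n))$ and a nonatomic ergodic measure $\mu$ with the following property. No $C^2$ diffeomorphism of a closed manifold, with an absolutely continuous invariant probability, has $(X,\mu,T)$ as a factor.
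\end{maintheorem}

Thus the bound $\log p(n)=O(b(n))$ forces smooth realizability if and only if $\sum b(n)/n^2$ converges. For instance, complexity $\exp(n/\log^{1+\epsilon}n)$ is low enough, and complexity $\exp(n/\log n)$ is not.

Our next result concerns the deterministic $[T,T^{-1}]$ systems studied by Carrasco-Vargas \cite{CV}. Let $\tau=\mathbf 1_{[0,1/2)}-\mathbf 1_{[1/2,1)}$ on $\T=\R/\Z$, and let $R_\alpha\rtimes_\tau T$ be the map $(\theta,x)\mapsto(\theta+\alpha,T^{\tau(\theta)}x)$, with the product measure. An irrational is a \emph{Brjuno number} if the denominators of its convergents satisfy $\sum q_k^{-1}\log q_{k+1}<\infty$. Almost every number has this property.

\begin{maintheorem}\label{C}
If $\alpha$ is a Brjuno number and $T$ is invertible, ergodic and of finite entropy, then $R_\alpha\rtimes_\tau T$ has a smooth model on $\T^4$.
\end{maintheorem}

The main theorem of \cite{CV} states that, for nonatomic ergodic $T$, the skew product determines $T$ up to isomorphism and inversion. Hence each such $T$ of finite entropy can be recovered, up to inversion, from a smooth system on $\T^4$. This includes the systems of Theorem \ref{B}.

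\begin{remark}
To prove Theorem \ref{A} we cut orbits into blocks of geometrically growing lengths. Between two blocks of length $n$, the diffeomorphism has to permute roughly $p(n)$ small cubes. Using a hyperbolic flow as an amplifier, it can do so in little more than $\log p(n)$ steps. The series in Theorem \ref{A} is the proportion of time spent in this way.

Several ideas here are borrowed. Successive conjugations come from \cite{AK}, inducing to obtain a rotation factor from Kakutani equivalence theory \cite{Ka}, and long delays near a singularity from Kochergin flows \cite{Ko}. Amplification is the mechanism behind distortion in diffeomorphism groups \cite{CF}, and copying and then erasing data is Bennett's device \cite{Be}.
\end{remark}

\begin{remark}
To prove Theorem \ref{B} we show that, at many scales $n$, the past and the future of a smooth system become almost independent once a small fraction of $b(n)$ bits is revealed. This is in the spirit of Wyner's common information \cite{Wy}. The scales are found by the determinant argument behind the log-H\"older continuity of the density of states \cite{CS}, and the volume estimate is a relative of the volume lemma in \cite{BR}. Our subshift violates this property through inner product constraints, as in communication complexity \cite{CG}. We do not use \cite{OAI}.
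\end{remark}

\subsection{Manuscript organization}
Section \ref{s:pre} fixes notation. Theorem \ref{A} is proved in Sections \ref{s:model}--\ref{s:A}, in the following steps:
\begin{itemize}
\item We represent $T$ by a cocycle over a rotation, built from permutations of cubes (Section \ref{s:model}).
\item We approximate these permutations by short products of simple diffeomorphisms (Section \ref{s:cubes}).
\item We build a diffeomorphism of $\T^4$ which performs such products (Section \ref{s:smooth}).
\end{itemize}
The proof of Theorem \ref{B} is independent and occupies Sections \ref{s:cut}--\ref{s:B}. Theorem \ref{C} is proved in Section \ref{s:C}.

\section{Preliminaries}\label{s:pre}
Distances between distributions are taken in total variation. In estimates for derivatives, implied constants may depend on the order of the derivative. The proof of Theorem \ref{A} uses two absolute constants: a small $\gamma>0$ and a large integer $\Lambda$.

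\subsection{Towers of a rotation}
Let $\alpha=[0;1,a_0,a_1,\dots]$ with all $a_j\geq\Lambda$. We recall the usual partitions of $\T$ into two towers. There are intervals $\T=I_0\supset I_1\supset\cdots$ shrinking to $0$, whose endpoints are the multiples of $\alpha$ by two consecutive denominators. Cutting an orbit after each visit to $I_j$ divides it into \emph{blocks of level $j$}. These have two types, \emph{long} and \emph{short}, and obey the following rules.
\begin{itemize}
\item A block of level $0$, of either type, has one point.
\item A long block of level $j+1$ is a short block of level $j$ followed by $a_j$ long ones.
\item A short block of level $j+1$ is a single long block of level $j$.
\end{itemize}
We speak of parents, children and descendants in the obvious sense. The \emph{address} of a point lists the type of each block containing it, and the position of that block in its parent. Addresses identify the rotation with the cutting and stacking transformation given by these rules, which has a unique invariant probability.

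The points with a given position in a block of level $j$ of a given type form an interval, called a \emph{floor} of level $j$. Let $\ell_j=|I_j|$, and let $q_j$ be the number of points in a long block of level $j$. Then $\ell_j\asymp1/q_j$ and
\[
\Lambda\leq\ell_j/\ell_{j+1}\leq\max(a_j,a_{j+1})+1 .
\]
The endpoints of $I_j$ differ by $n\alpha$ with $|n|\leq q_j$. Their distances to $0$, and the lengths of the floors of level $j$, are at least $\ell_{j+1}/2$.

\subsection{Cocycles}
Let $Y=\R\times\T^2$, with coordinates $(t,u,v)$, and let $S_c$ be the map which adds $c$ to $t$. The measure of an $S_1$-invariant set is always computed modulo $S_1$. Let $\mathcal G$ be the group of measurable bijections $(z,y)\mapsto(z,g(z)y)$ of $\T\times Y$ which commute with $S_1$ and preserve the Lebesgue measure class.

We regard $\Phi\in\mathcal G$ as a cocycle, with skew product $(z,y)\mapsto(z+\alpha,\Phi(z)y)$. We say that $\Phi$ \emph{represents} an invertible nonsingular transformation $T$ of a space $X$ if there is a map $P\colon\T\times Y\to X$ such that, modulo null sets:
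\begin{itemize}
\item the fibers of $P$ are the orbits of the skew product;
\item $P\circ S_{-1}=T\circ P$;
\item a subset of $X$ is null exactly when its preimage is null.
\end{itemize}
One should think of $(z,t,u,v)$ as an orbit which crosses a section at time $t$, and of $P$ as giving its position at time $0$.

Cocycles $\Phi,\Phi'$ are \emph{cohomologous} if $\Phi(z)U(z)=U(z+\alpha)\Phi'(z)$ for some $U\in\mathcal G$. In that case $U$ descends to a conjugacy between the transformations they represent, and this conjugacy preserves measure classes.

Fix a measurable $r\colon\T\to\Z$. Let $(g_j)$ be a sequence in $\mathcal G$ such that, for almost every $z$, we have $g_j(z+\alpha)=g_j(z)$ for all large $j$. Put $G_k=g_0g_1\cdots g_{k-1}$. Then
\[
\Phi(z)=G_k(z+\alpha)\,S_{r(z)}\,G_k(z)^{-1}
\]
does not depend on $k$ for large $k$. We call it the cocycle \emph{generated} by $(g_j)$.

\begin{proposition}\label{p:coh}
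Let $(g_j)$ and $(g_j')$ be two such sequences, and suppose $g_j=g'_j$ outside an $S_1$-invariant set $D_j$. If the measures of $G_{j+1}D_j$ and of $G'_{j+1}D_j$ are summable, then the generated cocycles are cohomologous.
\end{proposition}
\begin{proof}
Let $U_k=G_kG_k'^{-1}$. Then $U_{k+1}=U_k$ outside $G'_{k+1}D_k$, and $U_{k+1}^{-1}=U_k^{-1}$ outside $G_{k+1}D_k$. By the Borel--Cantelli Lemma both sequences are eventually constant at almost every point. The limits are therefore nonsingular and inverse to each other. The identity $\Phi(z)U_k(z)=U_k(z+\alpha)\Phi'(z)$ holds for large $k$ and passes to the limit.
\end{proof}

\section{A combinatorial model over a rotation}\label{s:model}
Until the end of Section \ref{s:A} we fix $(X,\mu,T)$ as in Theorem \ref{A}.

\subsection{Markers}
We first need Rokhlin towers which add little complexity.

\begin{proposition}\label{p:mark}
Let $M\geq2$, let $\mathcal Q$ be a finite partition of $X$, and let $\epsilon>0$. There is $E\subset X$ such that, after removing a null set:
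\begin{enumerate}
\item The return times to $E$ are $M$ and $M+1$, and the latter has conditional probability less than $\epsilon$.
\item The laws of $\mathcal Q$ under $\mu$ and $\mu(\,\cdot\,|E)$ are $\epsilon$-close.
\item For each word of length $n$, at most $(n+1)^C$ sets $\{0\leq k<n:T^kx\in E\}$ occur among the points $x$ that begin with this word. Here $C$ is absolute.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $\beta$ slightly smaller than $1/M$ such that no $e^{2\pi il\beta}$ with $l\neq0$ is an eigenvalue of $T$. Let $G$ be large, and let $w$ be a word with $0<\mu[w]<1/G$. A \emph{marker} is an occurrence of $w$ with no other occurrence in the preceding $G$ places. Markers have positive frequency.

If $0$ and $g$ are consecutive markers of $x$, let $\beta_g=\lfloor g\beta\rfloor/g$. For $0\leq k<g$ put $\theta(T^kx)=\{k\beta_g\}$, and declare $T^kx\in E$ when $\{k\beta_g\}<\beta_g$. For large $G$ the return times are $M$ and $M+1$.

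As $G\to\infty$, the function $\theta\circ T-\theta$ converges uniformly to $\beta$ modulo $1$. Hence for $A\in\mathcal Q$, $l\neq0$ and every $N$,
\[
\limsup_{G\to\infty}\Big|\int_Ae^{2\pi il\theta}\,d\mu\Big|\leq\Big\|\frac1N\sum_{k<N}e^{2\pi ilk\beta}\,\mathbf 1_A\circ T^k\Big\|_2 .
\]
The right side tends to $0$ with $N$. So $\theta$ equidistributes on $A$, and $\mu(A\cap E)\to\beta\mu(A)$. This gives (2), and also (1) by Kac's formula.

For (3), the word $x_{[0,n)}$ and the last occurrence of $w$ starting in $[0,n)$ determine all occurrences starting there. One more bit tells whether the first of them is a marker, and then all markers in $[0,n)$ are known. They determine the visits to $E$ between them. On each of the at most two remaining intervals, the visits form a set $\{k:\{\theta_0+k\beta'\}<\beta'\}$. There are $O(n^4)$ such sets, since each is determined by the position of $(\theta_0,\beta')\in[0,1]^2$ relative to $O(n^2)$ lines.
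\end{proof}

\subsection{Choice of parameters}
The sequence $u_k=2^{-k}\log p(2^k)+(k+1)^{-2}$ is summable, and it is nonincreasing by subadditivity. Thus $c_k=u_k-u_{k+1}\geq0$ satisfies $\sum(k+1)c_k<\infty$. The function
\[
b(n)=\sum_{k\geq0}c_k\min\big(n,\sqrt{2^kn}\big)
\]
is a gauge with $\sum b(n)/n^2<\infty$ and $b(2^k)\geq2^ku_k$. Multiplying the $c_k$ by factors that tend slowly to infinity, we obtain a gauge $b^*$ with $\sum b^*(n)/n^2<\infty$ and $b^*/b\to\infty$.

We use a sparse sequence of levels $k_1<k_2<\cdots$, with $k_i\geq4^i$ and $k_{i+1}\geq k_i+2$. Put $a_{k_i}=2^i\Lambda$, and $a_j=\Lambda$ for all other $j$. This defines $\alpha$. Define lengths by $N_0=N_0'=1$ and
\[
N_{j+1}=(N_j'+d_j)+a_j(N_j+d_j),\qquad N'_{j+1}=N_j+d_j,\qquad M_i=N_{k_i}+d_{k_i}.
\]
Here $d_j$ is the least even integer above $b^*(a_jN_j)$, except that for $j=k_i+1$ it is the least even integer above $b^*(a_jN_j)+M_i/\gamma$. Each $k_i$ is chosen so large that
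\[
a_{k_i}/\gamma\leq d_{k_i}\leq2^{-i}N_{k_i}.
\]
Since $N_j\geq 2^j$ and $M_i/N_{k_i+1}\leq1/a_{k_i}$, we have
\begin{equation}\label{e:sum}
\sum_jd_j/N_j<\infty .
\end{equation}
In particular $N_j\asymp q_j$. Finally, let $L_j=C'b(a_jN_j)$, where $C'$ is a large constant fixed below, and let $Q_j$ be the least power of $2$ above $e^{L_j}$. The definitions give
\begin{equation}\label{e:par}
\begin{gathered}
\ell_j=e^{-O(j)},\qquad \ell_j/\ell_{j+1}=O(j),\qquad L_{j+1}\geq\sqrt\Lambda\,L_j,\\
1/\ell_j=O(j^2L_j),\qquad L_j=o(d_j),\qquad d_j=O(1/\ell_j).
\end{gathered}
\end{equation}
All cocycles will be generated with the function
\[
r(z)=1+\sum_jd_j\mathbf 1_{I_j}(z).
\]

\subsection{A hierarchy of blocks}
We now reproduce the blocks of the rotation along the orbits of $T$. A long (resp.\ short) block of level $j$ will be an interval of $N_j$ (resp.\ $N_j'$) integers. Each child of level $j$ receives a slot in its parent, whose length exceeds that of the child by $d_j$. The slots tile the parent. The child sits at the center of its slot, unless it is displaced by the rule below.

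Choose successively sets $E_i$ by Proposition \ref{p:mark}. We take $M=M_i$, and we let $\mathcal Q$ record the letters and the visits to $E_1,\dots,E_{i-1}$ at the times in $[-2M_i,2M_i]$. We take $\epsilon$ much smaller than $\epsilon_i=2^{-i}\exp(-N_{k_i}^2)$. The rule is as follows.
\begin{quote}
A block of level $k_i+1$ is moved to the right by the least amount which makes its first long child start at a visit to $E_i$. Its other long children are then moved so as to start at the following visits to $E_i$.
\end{quote}
These displacements are at most $M_i$ and $a_{k_i}$ respectively. Hence a block of level $j$ is always displaced by at most $\gamma d_j$ within its slot.

The \emph{name} of a block of level $j$ consists of its type, its letters, and the visits that it contains to the sets $E_i$ with $k_i<j$. The name of a block determines the displacements and names of its children. There are at most $2p(N_{j+1})(N_{j+1}+1)^{Cj}$ names of level $j+1$. We fix $C'$ so that this number is at most $Q_j$.

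At each visit to $E_i$ start a long block of level $k_i$, and call it an \emph{$i$-candidate}. All long descendants of level $k_i$ of an $(i+1)$-candidate are $i$-candidates. The frequency of times not covered by these descendants is
\[
O\Big(\frac1{a_{k_i}}+\sum_{k_i\leq j\leq k_{i+1}}\frac{d_j}{N_j}\Big),
\]
which is summable in $i$ by \eqref{e:sum}. So almost surely, for all large $i$, time $0$ lies in an $i$-candidate which descends from an $(i+1)$-candidate. These nested candidates exhaust $\Z$. Together with their descendants they form a hierarchy of blocks that depends equivariantly on $x$.

Let $X_0$ be the set where time $0$ is a block of level $0$ of this hierarchy. Addresses define a factor map $z\colon X_0\to\T$ from the induced transformation to the rotation by $\alpha$. Let $\mu_z$ be the conditional measures on its fibers. We need to know that the names are nearly independent of $z$.

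\begin{proposition}\label{p:names}
For each level $j$ and each type there is a distribution $\nu_j$ on names with the following property. For almost every $z$, the $\mu_z$-law of the name of the block of level $j$ containing time $0$ is within $\exp(-N_j^2)$ of the distribution $\nu_j$ for its type. Moreover, $\mu_z$ is nonatomic.
\end{proposition}
\begin{proof}
Let $\nu_j$ be the $\mu$-law of the name of a block placed at a fixed location. If $j=k_i+1$, we first move this block according to the rule.

If the name of a parent has law $\nu_{j+1}$ and $j$ is not one of the $k_i$, then the name of each child has law exactly $\nu_j$, by stationarity. If $j=k_i$, each child lies at a fixed offset from the $c$-th visit to $E_i$ after a fixed time, for some $c$. At the first such visit, the law of the point is $\mu(\,\cdot\,|E_i)$ biased by the preceding return time. By item (1) of Proposition \ref{p:mark}, it is $\epsilon$-close to $\mu(\,\cdot\,|E_i)$. The same then holds at the later visits. By item (2), the name of each child has law within $\epsilon_i$ of $\nu_{k_i}$. The name of an $i$-candidate also has law within $\epsilon_i$ of $\nu_{k_i}$.

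It follows that any prescribed descendant of level $j$ of an $l$-candidate has a name whose law is within $\sum_{k_i\geq j}\epsilon_i\leq\exp(-N_j^2)$ of $\nu_j$. By convexity, the same bound holds if we prescribe the address only up to a level $j'\geq j$. As $l\to\infty$, the hierarchy around time $0$ coincides with that of an $l$-candidate outside a set of measure tending to $0$. Letting $l\to\infty$ and then $j'\to\infty$ proves the first claim.

The second claim follows by taking $j=k_i\to\infty$, because the largest measure of a word of length $n$ tends to $0$.
\end{proof}

\subsection{Cube maps}
A \emph{cube map} of order $Q$ and amplitude $D$ is a bijection of $Y$ which commutes with $S_1$, translates each cube of the grid of side $1/Q$ onto another one, and changes $\lfloor t\rfloor$ by at most $D$.

\begin{theorem}\label{t:model}
For each $j$ there are cube maps $\pi_j(z)$, of order $Q_j$ and amplitude $\gamma d_j$, such that the cocycle generated by $(\pi_j)$ represents $T$. The map $\pi_j(z)$ depends only on the type of the block of level $j+1$ containing $z$, and on which of its children contains $z$. Any finite number of the $\pi_j$ may be replaced by the identity.
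\end{theorem}
\begin{proof}
Identify $Y$ with $\Z\times[0,1)$ by separating $\lfloor t\rfloor$ and interleaving the binary digits of $\{t\},u,v$. Cubes of side $1/Q_j$ become intervals of length $Q_j^{-3}$, and translations between them remain translations.

Order the names of each level. For $x\in X_0$, let $w_j(x)$ be the name of the block of level $j$ containing time $0$. Let $y_j(x)$ be the $\mu_{z(x)}$-measure of the set of points whose sequence $(w_j,w_{j+1},\dots)$ lexicographically precedes that of $x$. Given $z$, this sequence determines $x$. Since $\mu_z$ is nonatomic, $y_j$ is an isomorphism from $\mu_z$ to Lebesgue measure.

Consider an orbit which is at $x\in X_0$ at time $n$. Put $n_0=n$, and obtain $n_{j+1}$ from $n_j$ by subtracting the displacement of the block of level $j$. Then
\[
(n_j,y_j)=\psi_j(z)(n_{j+1},y_{j+1}),
\]
where $\psi_j(z)$ exchanges at most $Q_j$ intervals, one for each name of level $j+1$. On each of them it adds a constant of size at most $\gamma d_j$ to the integer coordinate. If $z\notin I_k$, the next visit to $X_0$ lies in the same block of level $k$, and its coordinates at that level are $(n_k+r(z),y_k)$. Hence the cocycle generated by $(\psi_j)$ represents $T$, through the map $(z,n_0,y_0)\mapsto T^{-n}x$.

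Fix the type and the child as in the statement, and let $j$ be large. The permutation underlying $\psi_j(z)$ and the integer constants do not depend on $z$. By Proposition \ref{p:names}, the vector of lengths varies by $O(Q_j^{-3})$ in $\ell^1$. Round the translations to multiples of $Q_j^{-3}$, discard a bounded number of grid intervals at the ends of each exchanged interval, and extend to a permutation of the grid. We obtain a cube map $\pi_j(z)$. Outside a set of measure $O(Q_j^{-2})$, it has the same integer part as $\psi_j(z)$ and differs from it by $O(Q_j^{-3})$.

Let $U_k=(\pi_0\cdots\pi_{k-1})(\psi_0\cdots\psi_{k-1})^{-1}$. For large $k$, each of the two products has at most $\sum_{j<k}Q_j^3\leq Q_k$ discontinuities on $[0,1)$. So $U_{k+1}$ and $U_k$ differ by $O(Q_k^{-3})$ outside a set of measure $O(Q_k^{-2})$, and the same is true of their inverses. These maps preserve measure, so they converge in measure to a measure-preserving $U\in\mathcal G$. It is a cohomology between the two generated cocycles. This argument does not depend on the first few $\pi_j$.
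\end{proof}

\section{Permuting cubes}\label{s:cubes}
We identify each of the circles of $u$ and $v$ with the projective line, by $\hat u=\tan\pi u$ and $\hat v=\tan\pi v$. Fix a smooth $g\colon\T\to[-1,1]$ with $g(v)=\hat v$ when $|\hat v|\leq1/2$. A \emph{move} is a diffeomorphism of $Y$ of one of five kinds:
\begin{itemize}
\item the \emph{shears}, which add $\phi(t,u)$ to $\hat v$ or to $1/\hat v$, or add $\phi(t,v)$ to $\hat u$ or to $1/\hat u$, where $\phi\in C^\infty(\T^2)$;
\item the \emph{delays}, which add $c\,g(v)$ to $t$, where $c\in\R$.
\end{itemize}
We call $\phi$ or $c$ the \emph{coefficient} of the move.

\begin{proposition}\label{p:cubes}
There is an absolute constant $C_0$ with the following property. A cube map of order $Q\geq4$ and amplitude $D\geq1$ agrees, outside a set of measure $C_0/Q$, with a product of at most $C_0$ moves. The coefficients of the shears satisfy $\|\phi\|_{C^m}=O(Q^{C_0(m+1)})$. The coefficients of the delays are $\pm4D$ and have sum zero. Neither these signs nor the sequence of kinds depends on the cube map.
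\end{proposition}
\begin{proof}
Call a measure-preserving map \emph{available} if it has an approximation of this sort, with some absolute constant. Inverses and bounded products of available maps are available. Step functions on a grid of mesh $Q^{-3}$ are smoothed on a fraction $O(1/Q)$ of each cell, next to its boundary.

A planar rotation by an angle at most $\pi/2$ is a product of three elementary matrices, with entries smooth in the angle. So the following are available:

(i) the rotation of $v$ by a step function of $(t,u)$, and the rotation of $u$ by a step function of $(t,v)$.

The map $\kappa\colon\hat v\mapsto Q^{-10}\hat v$ is a product of four shears with constant coefficients. Outside a set of measure $1/Q$, it produces $|\hat v|\leq Q^{-9}$. We use it to obtain two more available maps.

(ii) The addition to $t$ of a step function $\delta(u)$ with $|\delta|\leq D$. Apply $\kappa$, add $\delta(u)/4D$ to $\hat v$, and delay with coefficient $4D$. Then subtract $\delta(u)/4D$ from $\hat v$, delay with coefficient $-4D$, and apply $\kappa^{-1}$.

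(iii) Any permutation $\varpi$ of the $Q^3$ equal arcs of the circle of $u$. Apply $\kappa$. If $u$ is in arc $i$, rotate $v$ by $(i+\frac12)Q^{-3}$. Now $i$ can be read from $v$, so we may rotate $u$ by $(\varpi(i)-i)Q^{-3}$. Next $i$ can be read from the new $u$, so we may rotate $v$ back. Finally apply $\kappa^{-1}$.

Write $\{t\},u,v$ in base $Q$. By (i) and (ii) we can add or subtract, modulo $Q$, the first digit of $u$ to or from the first digit of $v$ or of $\{t\}$, and conversely. Three such operations exchange two digits up to sign. By (iii) we can permute the first three digits of $u$. Hence there is an available $G$ which, modulo $S_1$ and up to signs, exchanges the first digits of $\{t\}$ and $v$ with the second and third digits of $u$.

Conjugating (ii) by $G$, we can add to $t$ any integer function, bounded by $D$, of the first digits of $\{t\},u,v$. This lets us cancel the carries into $\lfloor t\rfloor$ in the additions above, so we may assume that $G$ preserves $\lfloor t\rfloor$. For a cube map $\pi$, the map $G\pi G^{-1}$ is then the product of a map as in (ii) and a map as in (iii).
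\end{proof}

\section{Realizing cocycles by diffeomorphisms}\label{s:smooth}
Let $R_j$ be the convolution of $d_j\mathbf 1_{I_j}$ with a fixed even mollifier, rescaled to have radius $\omega_j=\ell_{j+2}/(j+1)^2$. Put $R=1+\sum_jR_j$, which is smooth for $z\neq0$. Since $\Lambda$ is large,
\begin{equation}\label{e:R}
R_j=d_j\ \text{ for }|z|\leq\ell_{j+2},\qquad R_j\geq d_j/3\ \text{ on }I_j\cup\bigcup_{l>j}\operatorname{supp}R_l .
\end{equation}
A \emph{routine of level $j$} is a product of at most $C_0$ moves whose coefficients depend smoothly on $z$, vanish unless $R_j(z)\geq d_j/4$, and satisfy the following bounds as $j\to\infty$.
\begin{itemize}
\item For a shear, each derivative of the coefficient, in all variables including $z$, is at most $e^{O(L_j)}$.
\item For a delay, $|c(z)|\leq4\gamma d_j$ and $|c^{(m)}(z)|\leq\ell_j^{-1-m-o(1)}$.
\end{itemize}

\begin{theorem}\label{t:smooth}
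Suppose that $\gamma$ is small in terms of $C_0$, and that $j_*$ is large. Let $V_j,W_j$ be routines of level $j$, trivial for $j<j_*$. Then the cocycle
\[
\Phi(z)=W_0(z)W_1(z)\cdots\;S_{R(z)}\;\cdots V_1(z)V_0(z)
\]
represents a $C^\infty$ diffeomorphism of $\T^4$ with the Lebesgue measure class.
\end{theorem}
\begin{proof}
\emph{Step 1: a slow flow.} Consider the coordinates $(s,z)\in[-\frac12,\frac12]\times\T$, with $(\frac12,z)$ glued to $(-\frac12,z+\alpha)$. Choose $\frac12>s_0>s_1>\cdots$ tending to $0$ so slowly that
\begin{equation}\label{e:slack}
s_{j+1}d_j/L_j\to\infty,
\end{equation}
and with $1/(s_j-s_{j+1})=O(j^2)$. The \emph{chamber} $J_j$ is the middle third of $[s_{j+1},s_j]$.

Let $p_j\geq0$ be an even smooth function of integral $1$, supported in $|s|<s_j$. We require that it equal $1/4$ for $|s|\leq s_{j+1}$, that it be constant on $J_j$ with $\int_{J_j}p_j=1/4$, and that each of its derivatives grow polynomially in $j$. Put
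\[
\Pi(s,z)=1+\sum_jR_j(z)p_j(s).
\]
The flow $\dot s=1/\Pi$, $\dot z=0$ takes time $R(z)$ to go from $s=-\frac12$ to $s=\frac12$. On each chamber, $\Pi$ does not depend on $s$.

\emph{Step 2: the smooth structure.} We open the point $(0,0)$ into a segment, along which the orbits can move from side to side. Let $\zeta_0$ be a smooth lift of a circle map of degree one which vanishes on $[-\frac14,\frac14]$, equals $\pm\exp(-1/(|w|-\frac14))$ just outside this interval, and has positive derivative on the rest of the circle.

Let $e(s)$ be smooth, even and nondecreasing in $|s|$, with $e=\min(1,1000\ell_j)$ on $J_j$ and $e=1$ near $\pm\frac12$. By \eqref{e:par} we may assume that its derivatives are at most $e(s)^{1-o(1)}$ as $s\to0$. Let $\sigma(s)$ be an even function, chosen in Step 3. It will be smooth for $s\neq0$, bounded by $1/10$, and supported in the chambers $\pm J_j$ with $j\geq j_*$, where its derivatives grow polynomially in $j$. Introduce a coordinate $w\in\T$ by
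\[
z=\zeta(s,w)=(1-e(s))\,\zeta_0(w)+e(s)\,(w-\sigma(s)).
\]
The coordinates $(s,w)$ define a smooth two-torus. The pair $(s,z)$ is a coordinate system outside $Z=\{0\}\times[-\frac14,\frac14]$.

Let $\varrho=e(s)+|z|$. Near $Z$ we have $\varrho\asymp e(s)+|\zeta_0(w)|$. Hence all derivatives of $\zeta$ are at most $\varrho^{1-o(1)}$, while $\zeta_w$ is at least a constant times $\varrho$. If $\varrho\leq\ell_{j+2}$, then $\Pi\geq d_j/4$. On the support of $R_jp_j$ we have $\varrho=O(\ell_{j-1})$. Since $d_j=\ell_j^{-1+o(1)}$, it follows that
\[
\Pi\geq\varrho^{-1+o(1)},\qquad|\partial_s^a\partial_z^m\Pi|\leq\varrho^{-1-m-o(1)},\qquad|\partial_s^a\partial_z^m(1/\Pi)|\leq\varrho^{1-m-o(1)} .
\]
In the coordinates $(s,w)$ our vector field is
\[
\xi=\frac1\Pi\Big(\partial_s-\frac{\zeta_s}{\zeta_w}\,\partial_w\Big).
\]
In the chain rule, each $\partial_z$ comes with a derivative of $\zeta$. So all derivatives of $\xi$ are at most $\varrho^{1-o(1)}$, and $\xi$ extends smoothly by zero on $Z$.

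\emph{Step 3: the amplifier.} Let $\lambda\colon\T\to\R^2$ be smooth and equal to $0$, $(\pm1,0)$ and $(0,\pm1)$ within distance $1/100$ of $0$, $\pm1/20$ and $\pm1/10$ respectively. Let $\iota(s)$ be odd and smooth, equal to $s$ for $|s|\leq s_0$, and zero near $\pm\frac12$. On the four-torus with coordinates $(s,w,u^*,v^*)$ consider the smooth vector field
\[
\xi+\iota(s)\big(\lambda_1(w)\,\hat u^*\partial_{\hat u^*}+\lambda_2(w)\,\hat v^*\partial_{\hat v^*}\big).
\]
Let $\Theta(s,z)=\int_{-1/2}^s\iota\,\lambda\,\Pi\,ds'$, where $z$ is held fixed. The integrand is odd in $s$. Thus $\Theta$ is even in $s$ and vanishes near $s=\pm\frac12$. We use this symmetry to define it also for $z=0<s$. The coordinates $u,v$ given by
\[
\hat u^*=e^{\Theta_1}\hat u,\qquad\hat v^*=e^{\Theta_2}\hat v
\]
are constant along the flow.

We now choose $\sigma$. For $j\geq j_*$, divide $J_j$ into $45C_0$ equal \emph{stations}, and assign the five kinds of moves to them cyclically. In a delay station put $\sigma=0$. In a shear station, let $\sigma$ rest at one of $\pm1/20,\pm1/10$ on an interval in the first third, at $0$ on the middle third, and at the opposite value on an interval in the last third. The two outer resting intervals have the same integral of $|s|$, which is at least a constant times $s_{j+1}|J_j|$. Elsewhere $\sigma=0$, apart from transitions which fill a fraction $j^{-2}$ of $J_j$.

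Suppose $R_j(z)\geq d_j/8$. From $s=-\frac12$ until the end of $-J_j$, the orbit satisfies $w=\sigma(s)+z/e(s)$ with $|z/e(s)|\leq1/500$. So the contributions of the two resting intervals of a station to $\Theta$ cancel exactly. The time spent in chamber $l$ is $O(1/\ell_l)$, so by \eqref{e:par} the transitions in all chambers $l\leq j$ contribute $O(L_j)$. Choosing the resting values appropriately, we obtain the following in the middle thirds of the stations of $\pm J_j$, for a constant $c_1>0$.
\begin{itemize}
\item For a shear of $\hat v$, we have $\Theta_2\leq-c_1s_{j+1}d_j$ and $\Theta_1=O(L_j)$.
\item For a shear of $1/\hat v$, we have $\Theta_2\geq c_1s_{j+1}d_j$ and $\Theta_1=O(L_j)$.
\item For the shears of $\hat u$ and $1/\hat u$, the same holds with the indices exchanged.
\item For a delay, $\Theta=O(L_j)$.
\end{itemize}
In these places $\Theta$ does not depend on $s$, and its derivatives are $e^{O(j)}$.

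\emph{Step 4: the moves.} We place the moves of $V_j$, in order, in stations of $-J_j$ of the right kinds. We place those of $W_j$ in stations of $J_j$.

To perform a delay, replace $\Pi$ in the formula for $\xi$ by $\Pi+c(z)\tilde p(s)g(v^*)$. Here $\tilde p$ is a bump function of integral $1$ in the middle third of the station. For small $\gamma$ the added term is at most $\Pi/2$ in absolute value. It obeys the same derivative bounds as $\Pi$, so the vector field stays smooth. Since $\lambda=0$ there, $u$ and $v$ remain constant.

This adds $c(z)g(v^*)$ to the passage time, while we want $c(z)g(v)$. We therefore precede the delay by four shears whose product multiplies $\hat v$ by the value of $e^{-\Theta_2}$ at that station, and we follow it by their inverses. The coefficients of these shears have derivatives $e^{O(L_j)}$. We cut them off in the region $d_j/8<R_j<d_j/4$, where $c(z)=0$. Each routine now has at most $9C_0$ moves, so there are enough stations. Let $\varphi_t$ be the resulting smooth flow.

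To perform a shear, say the addition of $\phi(z,t,u)$ to $\hat v$, let $s_*$ be the center of its station, and let $\theta=\int_{s_*}^s\Pi\,ds'$. Put
\[
\theta_*(z)=\int_{-1/2}^{s_*}\Pi\,ds\quad\text{if }s_*<0,\qquad\theta_*(z)=-\int_{s_*}^{1/2}\Pi\,ds\quad\text{if }s_*>0,
\]
with the unmodified $\Pi$. Fix $\beta\in C_c^\infty(-1,1)$ with $\sum_{n\in\Z}\beta(\,\cdot+n)=1$. The \emph{kick} at this station adds
\[
\beta(\theta)\,\phi\big(z,-\theta-\theta_*(z),u\big)
\]
to $\hat v$. It is supported in the middle third, since $j_*$ is large.

In the smooth coordinates, the kick adds $e^{\Theta_2}$ times this function to $\hat v^*$. Since $\Theta_1=O(L_j)$, its $C^m$ distance to the identity is at most
\[
\exp\big(-c_1s_{j+1}d_j+O(L_j)\big).
\]
By \eqref{e:slack} this tends to $0$ for every $m$. The same holds for its inverse and for the other three kinds of shears. The kicks have disjoint supports, so together they define a $C^\infty$ diffeomorphism $K$. We set $f=\varphi_1\circ K$.

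\emph{Step 5: the cocycle.} View an orbit of $f$ as following the flow and being kicked at integer times. Suppose that it crosses $s=-\frac12$ at the real time $t$, with coordinates $(z,u,v)$. Update $t$ by adding each delay as it occurs, and by adding $R(z)$ when the orbit passes $s=0$. Then the orbit reaches the center of a shear station at time $t+\theta_*(z)$. At a nearby integer time $n$ it has $\theta=n-t-\theta_*(z)$. The kicks it receives there thus add up to the shear with coefficient $\phi(z,t,u)$.

Hence the next crossing of the section is described by $(z+\alpha,\Phi(z)(t,u,v))$. For $z\notin\Z\alpha$, let $P(z,t,u,v)$ be the position of the orbit at time $0$. Near each such point $P$ is given by a local diffeomorphism. Its image has full measure, and its fibers are the orbits of the skew product. So $\Phi$ represents $f$.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{s:A}
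We first compare $R$ with the integer function $r$.

\begin{proposition}\label{p:eta}
We have $R_j(z)-d_j\mathbf 1_{I_j}(z)=\eta_j(z+\alpha)-\eta_j(z)$, where $\eta_j$ vanishes outside a set of measure $O(j^{-2})$. Modulo $1$, the function $\eta_j$ is smooth, with derivatives $e^{O(j)}$.
\end{proposition}
\begin{proof}
Let $z_-,z_+$ be the endpoints of $I_j$. The left side equals $\chi(z-z_-)-\chi(z-z_+)$, where $\chi$ is $d_j$ times the difference between the mollified Heaviside function and the Heaviside function. The function $\chi$ is supported in $[-\omega_j,\omega_j]$, and it is smooth modulo $1$ because $d_j$ is an integer. Since $z_+-z_-=n\alpha$ with $|n|\leq q_j$, we can take for $\eta_j$, up to sign, a sum of $|n|$ translates of $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $(\pi_j)$ from Theorem \ref{t:model}, with $\pi_j$ the identity for $j<j_*$. For $j\geq j_*$, apply Proposition \ref{p:cubes} to each $\pi_j(z)$, with $Q=Q_j$ and $D=\gamma d_j$. Multiply the coefficients of the shears by a smooth function of $z$ with values in $[0,1]$ and derivatives $e^{O(L_j)}$. We choose it to vanish near the endpoints of each floor of level $j+1$, to equal $1$ on all but a fraction $1/Q_j$ of the floor, and to be the same, up to translation, on all floors of one tower.

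Call the resulting product $h_j(z)$, and let $h_j$ be the identity for $j<j_*$. The coefficients of $h_j$ are smooth on all of $\T$, and
\begin{equation}\label{e:inv}
h_j(z+\alpha)=h_j(z),\ \text{ move by move, for }z\notin I_j .
\end{equation}
Also $h_j=\pi_j$ outside a set $D_j$ of measure $O(1/Q_j)$. Delays have Jacobian $1$, and a shear has Jacobian $O(1+\phi^2)$. So the Jacobian of $h_j$ is at most $Q_j^{C_1}$, with $C_1$ absolute. By \eqref{e:par}, we can fix $\Lambda$ so that $\prod_{j<k}Q_j^{C_1}\leq Q_k^{1/2}$ for large $k$.

We apply Proposition \ref{p:coh} twice. The sequences $(\pi_j)$ and $(S_{\eta_j}\pi_j)$ preserve measure and differ on sets of summable measure, so they generate cohomologous cocycles. Next let $g_j=S_{\eta_j}h_j$ and $g'_j=S_{\eta_j}\pi_j$. These bijections agree outside $D_j$, so $g_jD_j=g_j'D_j$. Therefore $G_{k+1}D_k=G_kg'_kD_k$ has measure $O(Q_k^{-1/2})$, and $G'_{k+1}D_k$ has measure $O(Q_k^{-1})$. We conclude that the cocycle $\Phi$ generated by $(g_j)$ represents $T$.

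It remains to put $\Phi$ in the form required by Theorem \ref{t:smooth}. Let $\bar\eta_j=\eta_0+\dots+\eta_j$ and $H_j=S_{\bar\eta_j}h_jS_{-\bar\eta_j}$. Conjugation by a translation only shifts the variable $t$ in the coefficients of the shears. So by Proposition \ref{p:eta}, $H_j$ is a product of moves with the same kind of bounds as $h_j$. Since $G_{k+1}=H_0\cdots H_kS_{\bar\eta_k}$, for large $k$ we have
\begin{equation}\label{e:Phi}
\Phi(z)=H_0(z+\alpha)\cdots H_k(z+\alpha)\,S_{R(z)}\,H_k(z)^{-1}\cdots H_0(z)^{-1}.
\end{equation}
Let $W_j(z)$ and $V_j(z)$ be obtained from $H_j(z+\alpha)$ and $H_j(z)^{-1}$ by multiplying all coefficients by $\chi_0(R_j(z)/d_j)$. Here $\chi_0$ is a smooth function increasing from $0$ to $1$ on $[1/4,1/3]$ and constant on either side. These are routines of level $j$.

This replacement does not change \eqref{e:Phi}. Indeed, let $j$ be the first index with $R_j(z)<d_j/3$. The factors with smaller indices are unchanged. By \eqref{e:R}, for every $l\geq j$ we have $z\notin I_l$ and
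\[
\bar\eta_l(z+\alpha)-\bar\eta_l(z)\equiv R(z)\pmod1 .
\]
By \eqref{e:inv}, the two factors of index $l$ then cancel across $S_{R(z)}$, move by move, both before and after the replacement.

By Theorem \ref{t:smooth}, $\Phi$ also represents a $C^\infty$ diffeomorphism $f$ of $\T^4$. Thus $T$ is conjugate to $f$ by a bijection which sends $\mu$ to a probability equivalent to volume.
\end{proof}

\section{Cutting orbits of a diffeomorphism}\label{s:cut}
We turn to Theorem \ref{B}, and we no longer use the notation of Sections \ref{s:pre}--\ref{s:A}. Logarithms and entropies are now in base $2$.

Let $f$ be a $C^2$ diffeomorphism of a closed Riemannian manifold $M$ of dimension $d$. Constants may depend on $f$. For $x\in M$ write $x_t=f^tx$. For an interval of integers $I=[t_0,t_1]$, consider the surjective operator
\[
\mathcal L_I\colon\bigoplus_{t_0\leq t\leq t_1}T_{x_t}M\to\bigoplus_{t_0<t\leq t_1}T_{x_t}M,\qquad(v_t)\mapsto(v_t-Df\,v_{t-1}).
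\]
Let $\kappa_I(x)$ be the inverse of its smallest singular value. Thus $\kappa_I(x)$ is the maximum of $|\omega|/|\mathcal L_I^*\omega|$. Extending $\omega$ by zero shows that $\kappa_J\leq\kappa_I$ for $J\subset I$.

The next result shows that large values of $\kappa$ are rare. It is the source of the series in Theorem \ref{B}.

\begin{proposition}\label{p:rare}
Let $0=D_0\leq D_1\leq\dots\leq D_k$. Suppose that for each $j\geq1$ the interval $I$ contains $n_j$ disjoint intervals $J$ with $\log\kappa_J(x)>D_j$. Then
\[
\sum_{j\geq1}(D_j-D_{j-1})\,n_j=O(|I|).
\]
\end{proposition}
\begin{proof}
Deleting the columns of $\mathcal L_I$ that correspond to $t_0$ leaves a unipotent matrix. By the Cauchy--Binet formula, the product of the singular values $\varsigma$ of $\mathcal L_I$ is at least $1$. They are bounded above, so $\sum\log^+(1/\varsigma)=O(|I|)$.

Each interval $J$ gives a unit vector $\omega$ with $|\mathcal L_I^*\omega|<2^{-D_j}$. Both $\omega$ and $\mathcal L_I^*\omega$ are supported in $J$. By the min-max principle, at least $n_j$ singular values are smaller than $2^{-D_j}$. Summing over $j$ gives the claim.
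\end{proof}

Where $\kappa$ is moderate, the joint law of past and future is dominated by a short average of product laws. Let $B_I(x,\rho)$ denote the ball for the metric $(\sum_{t\in I}\operatorname{dist}(x_t,y_t)^2)^{1/2}$.

\begin{proposition}\label{p:cut}
Let $I_-=[t_0,0]$ and $I_+=[0,t_1]$, with $t_0<0<t_1$, and let $I=I_-\cup I_+$. Let $K\geq|I|$ be large, and put $\rho=K^{-4}$. Let $\Gamma\subset M$ be measurable, and let $F_\pm$ be measurable functions on $M$ with finitely many values. Suppose that for each $x\in\Gamma$ we have $\kappa_I(x)\leq K$, and that $F_\pm$ is constant on $B_{I_\pm}(x,\rho)$. Then there are $N=O(K^{6d})$ pairs of probability vectors $(p_l,q_l)$ such that, for all $a,a'$,
\[
\vol\{x\in\Gamma:F_-(x)=a,\ F_+(x)=a'\}\leq\frac CN\sum_{l=1}^Np_l(a)\,q_l(a').
\]
\end{proposition}
\begin{proof}
Put $\sigma=K^{-6}$, so that $K\rho^2\ll\sigma\ll\rho/K$. We first prove that for $x\in\Gamma$,
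\begin{equation}\label{e:ball}
\vol B_I(x,4\rho)\leq C\sigma^{-d}\vol^{2}\{(y,y')\in B_{I_-}(x,\rho)\times B_{I_+}(x,\rho):\operatorname{dist}(y,y')\leq\sigma\},
\end{equation}
where $\vol^2$ is the product measure.

Work in exponential charts along the orbit of $x$, and let $f_t$ be the expression of $f$ at $x_t$. Let $J$ be one of $I,I_-,I_+$. Orbit segments near that of $x$ are the zeros of the map $\mathcal F(v)=(v_t-f_{t-1}(v_{t-1}))_t$, and $D\mathcal F(v)=\mathcal L_J+O(|v|)$ in operator norm. The operator $\mathcal L_J$ has a right inverse of norm at most $K$. By the implicit function theorem, these zeros form a graph over the ball of radius $10\rho$ in $\ker\mathcal L_J$, with height $O(K\rho^2)$ and slope $O(K\rho)$. The graph contains all zeros of norm at most $10\rho$.

Parametrize both the kernel and the graph by their coordinate at time $0$. The squared norm on the kernel becomes the form $G_J(v)=\sum_{t\in J}|Df^tv|^2$. The projection from the kernel to the graph becomes an injective map $h_J$ from $\{G_J\leq100\rho^2\}$ to $T_xM$, with $|h_J(v)-v|=O(K\rho^2)$.

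We claim that $h_J$ has Jacobian $1+o(1)$. Write $D\mathcal F=[A_0\,|\,A']$, where $A_0$ consists of the columns of time $0$. The square matrix $A'$ satisfies $|\det A'|=\prod_{t\in J,\,t<0}|\det Df_t|$. With $B=A'^{-1}A_0$, the squared area element of the graph in the coordinate at time $0$ is
\[
\det(1+B^*B)=\det(1+BB^*)=\det(D\mathcal F\,D\mathcal F^*)/(\det A')^2 .
\]
Along the graph, each of the at most $dK$ singular values of $D\mathcal F$ varies by a factor $1+O(K\rho)$, and each $\det Df_t$ by a factor $1+O(\rho)$. So the area element is $(1+o(1))\sqrt{\det G_J}$. Since the slope is $o(1)$, the claim follows. In particular, $\vol B_I(x,4\rho)=O(\rho^d/\sqrt{\det G_I})$.

Now let $\upsilon\in T_xM$ with $|\upsilon|\leq\sigma/2$. Solve $\mathcal L_Iv=\omega$, where $\omega$ equals $\upsilon$ at time $0$ and vanishes elsewhere, with $|v|\leq K\sigma$. The vectors $v_+=v_0$ and $v_-=Df\,v_{-1}$ satisfy $v_+-v_-=\upsilon$ and $G_{I_\pm}(v_\pm)=o(\rho^2)$. For each $u$ with $G_I(u)\leq\rho^2/4$, the pair
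\[
\big(h_{I_-}(v_-+u),\,h_{I_+}(v_++u)\big)
\]
lies in the set on the right of \eqref{e:ball}. Integrating over $u$ and $\upsilon$, we see that this set has measure at least a constant times $\sigma^d\rho^d/\sqrt{\det G_I}$. This proves \eqref{e:ball}.

Take a maximal $4\rho$-separated subset of $\Gamma\cap\{F_-=a,F_+=a'\}$, for the metric of $I$. The products $B_{I_-}(x,\rho)\times B_{I_+}(x,\rho)$ around its points are disjoint. Summing \eqref{e:ball}, we bound the volume in the statement by
\[
C\sigma^{-d}\vol^2\{(y,y'):\operatorname{dist}(y,y')\leq\sigma,\ F_-(y)=a,\ F_+(y')=a'\}.
\]
Finally, cover $M$ by $N\asymp\sigma^{-d}$ balls of radius $\sigma$. Let $p_l$ and $q_l$ be the laws of $F_-$ and $F_+$ under normalized volume on the double of the $l$-th ball.
\end{proof}

\section{A subshift with constraints at every scale}\label{s:code}
Let $b$ be as in Theorem \ref{B}. Decreasing $b$ if needed, we assume that $b(n)/n\to0$ and $b(1)=1$. Let $j_i$ be the first $j\geq0$ with $b(2^j)/2^j\leq2^{-i}$. Since $b$ is a gauge, $J_i=j_{i+1}-j_i\geq2$. We call $[j_i,j_{i+1})$ the $i$-th \emph{layer}. The hypothesis on $b$ says that
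\begin{equation}\label{e:div}
\sum_i2^{-i}J_i=\infty .
\end{equation}
Let $\epsilon_j$ interpolate linearly between the values $\epsilon_{j_i}=2^{-i}$, and put
\[
m_j=\lceil6\cdot2^j\epsilon_j\rceil+7,\qquad c_j=2m_j-m_{j+1}.
\]
Since $\epsilon_{j+1}\geq\frac23\epsilon_j$, we have $0<c_j<m_j$, and $m_j-m_{j-1}\geq m_j/5$ for large $j$. In layer $i$ we have $m_j\asymp2^{j-i}\asymp b(2^j)$ and
\begin{equation}\label{e:c}
6\cdot2^{j-i}/J_i\leq c_j\leq6\cdot2^{j-i}/J_i+9 .
\end{equation}

We define sets $\W_j$ of $2^{m_j}$ words of length $2^j$. Let $\W_0$ be an alphabet with $2^{m_0}=2^{13}$ letters. Given $\W_j$, write $m=m_j$ and $c=c_j$. Consider the bipartite graph on two copies of $\mathbb F_2^{\,c}\times\mathbb F_{2^{m-c}}$ in which $(x,x')$ is joined to $(y,y')$ when
\[
x+y=\operatorname{pr}(x'y').
\]
Here $\operatorname{pr}\colon\mathbb F_{2^{m-c}}\to\mathbb F_2^{\,c}$ is a linear map of maximal rank. The graph is regular and has $2^{m_{j+1}}$ edges. Label each of its sides bijectively by $\W_j$, and let $\W_{j+1}$ consist of the concatenations $ww'$ along the edges. The labelings will be chosen in Proposition \ref{p:robust}.

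\begin{proposition}\label{p:mix}
If $c\leq m/2$, then the adjacency matrix of this graph differs from the constant matrix with entries $2^{-c}$ by at most $2^{(m+c)/2}$ in operator norm.
\end{proposition}
\begin{proof}
The adjacency matrix is $2^{-c}\sum_\chi\chi(x)\chi(y)\chi(\operatorname{pr}(x'y'))$, where $\chi$ runs over the characters of $\mathbb F_2^{\,c}$. For nontrivial $\chi$, the matrix $\chi(\operatorname{pr}(x'y'))$ has orthogonal rows, because $\operatorname{pr}$ is onto. So the corresponding summand has norm $2^c\,2^{(m-c)/2}$.
\end{proof}

By regularity, each half of a uniform word of $\W_{j+1}$ is uniform in $\W_j$. Hence there is a stationary process with a dyadic hierarchy of blocks, distributed according to Haar measure on the odometer, in which each block of level $j$ carries a uniform word of $\W_j$ given the hierarchy. We record the hierarchy in a second coordinate by the period-doubling Toeplitz subshift, which has linear complexity. This defines a nonatomic system $(X,\mu,T)$. For $2^{j-1}<n\leq2^j$ we have $p(n)=O(n^24^{m_j})$, and so $\log p(n)=O(b(n))$.

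The system is ergodic. Indeed, consider the frequency of a fixed word of $\W_j$ among the blocks of level $j$ in a uniform word of $\W_l$. Its variance is nonincreasing in $l$. By Proposition \ref{p:mix}, it is multiplied by at most $3/4$ at each large $l$ with $c_l\leq m_l/4$. There are infinitely many such $l$, since $(J_i)$ is unbounded by \eqref{e:div}. So all word frequencies are almost surely constant.

We next show that a word can be almost recovered from a noisy copy. Let $d_H$ count the places where two words differ.

\begin{proposition}\label{p:robust}
The labelings can be chosen so that the following holds. If $U$ is uniform in $\W_{j_i}$, and $V$ is any random word with $\mathbb E\,d_H(U,V)\leq\delta2^{j_i}$, then
\[
H(U|V)\leq(8\delta+o(1))\,m_{j_i}\qquad\text{as }i\to\infty .
\]
\end{proposition}
\begin{proof}
Let $\lambda_i=24\cdot2^{-i}$. For $l\geq i$, let $\phi_l(i)$ be the mean of $2^{-\lambda_id_H(w,w')}$ over independent uniform $w,w'\in\W_l$.

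Choose the two labelings at step $l$ at random. Two distinct pairs of words are then both edges with probability at most $2\cdot4^{-c_l}$. So the expected contribution of distinct words to $\phi_{l+1}(i)$ is at most $2\phi_l(i)^2$. By Markov's inequality and a union bound over $i\leq l$, we can fix labelings with
\begin{equation}\label{e:rec}
\phi_{l+1}(i)\leq2^{l-i+3}\phi_l(i)^2+2^{-m_{l+1}}\qquad\text{for all }i\leq l .
\end{equation}

Fix $i$. Letters are uniformly distributed, so two random words of $\W_i$ agree in at least half of the places with probability at most $2^{-12}$. Hence $\phi_i(i)\leq2^{-11}$. Put $\psi_l=-\log\phi_l(i)-(l-i)-5$. Then $\psi_i\geq6$, and \eqref{e:rec} gives
\[
\psi_l\geq\min\big(2\psi_{l-1},\ 6\cdot2^l\epsilon_l-(l-i)\big)\qquad\text{for }l>i .
\]
Thus $2^{-j_i}\psi_{j_i}$ is at least the minimum of $6\cdot2^{-i}$ and of the numbers $6\epsilon_l-(l-i)2^{-l}$, for $i<l\leq j_i$. If $l\leq j_{i-1}$, this number is at least $11\cdot2^{-i}$. If $l>j_{i-1}\geq2i-2$, it is at least $(6-o(1))2^{-i}$. Therefore
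\[
m_{j_i}+\log\phi_{j_i}(i)=o(m_{j_i}).
\]

Let $U'$ be a copy of $U$ that is conditionally independent of $U$ given $V$. It is uniform, and $\mathbb E\,d_H(U,U')\leq2\delta2^{j_i}$. By the Gibbs and Jensen inequalities,
\[
H(U|V)\leq H(U|U')\leq\lambda_i\,\mathbb E\,d_H(U,U')+\log\big(2^{m_{j_i}}\phi_{j_i}(i)\big).
\]
Since $\lambda_i2^{j_i}\leq4m_{j_i}$, this is the claim.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{s:B}
\begin{proof}[Proof of Theorem \ref{B}]
Suppose that the system of Section \ref{s:code} is a factor of $(M,\nu,f)$, where $f$ is $C^2$ and $\nu$ has density $\varphi$. Pull back the letters and the hierarchy to $M$. Let $\nu_j$ be $\nu$ conditioned on a block of level $j$ starting at time $0$. Then
\begin{equation}\label{e:avg}
\nu=2^{-j}\sum_{0\leq t<2^j}f^t_*\nu_j,\qquad\nu_j=\tfrac12\big(\nu_{j+1}+f_*^{2^j}\nu_{j+1}\big).
\end{equation}

Let $\delta=10^{-5}$. Choose a function $\xi\colon M\to\W_0$ which equals the letter at time $0$ outside a set of measure $\delta$, and which is constant on the atoms of a partition generated by finitely many balls. Monotone functions are differentiable almost everywhere. So we can choose the radii so that the points within $\rho$ of the bounding spheres have $\nu$-measure $O(\rho)$.

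\emph{Step 1: choice of a scale.} Let $K_j=2^{m_j/(1000d)}$. Apply Proposition \ref{p:rare} to a block of very high level, with $D_j=\log K_j$ and with its subblocks of level $j+1$ as the intervals $J$. Integrating and using \eqref{e:avg}, we obtain
\[
\sum_j\epsilon_j\,\nu_{j+1}\{\kappa_{[0,2^{j+1})}>K_j\}<\infty .
\]
The layers with $J_i<2^{i/2}$ contribute a finite amount to \eqref{e:div}. Hence there is a sequence of layers with $J_i\geq2^{i/2}$ along which the average of $\nu_{j+1}\{\kappa_{[0,2^{j+1})}>K_j\}$ over the layer tends to $0$. All limits below are along this sequence.

Put $\ell=2^{j_i}$. Cut the $\xi$-itinerary of a point into pieces of length $\ell$, starting at time $0$, and replace each piece by a nearest word of $\W_{j_i}$. We call the result the \emph{decoded itinerary}. For $j\geq j_i$, let $H_j$ be the conditional entropy under $\nu_j$ of the true word on $[0,2^j)$, given the decoded itinerary on that interval. Decoding at most doubles the number of errors. So $H_{j_i}\leq(16\delta+o(1))m_{j_i}$ by Proposition \ref{p:robust}.

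Under $\mathbb P=\nu_{j+1}$, let $U_1,U_2\in\W_j$ be the true words on the two halves of $[0,2^{j+1})$. Let $V_1,V_2$ be the decoded itineraries there. By \eqref{e:avg} and the concavity of conditional entropy,
\[
\Delta_j:=H(U_1|V_1)+H(U_2|V_2)-H(U_1,U_2|V_1,V_2)\leq2H_j-H_{j+1}.
\]
The sum of $2^{-j-1}\Delta_j$ over the layer is thus at most $H_{j_i}/\ell\leq(96\delta+o(1))2^{-i}$. By \eqref{e:c}, the average of the nonnegative numbers $\Delta_j/c_j$ is at most $32\delta+o(1)$. We can therefore fix $j$ in the second half of the layer with
\begin{equation}\label{e:scale}
\Delta_j\leq c_j/100,\qquad\mathbb P\{\kappa_{[0,2^{j+1})}>K_j\}\leq1/100 .
\end{equation}
Write $n=2^j$, $m=m_j$, $c=c_j$ and $K=K_j$. Since $j-j_i\geq J_i/2$ and $J_i\geq2^{i/2}$, the bounds \eqref{e:c} give
\begin{equation}\label{e:sizes}
\ell+\log n=o(c),\qquad c=o(m).
\end{equation}
In particular $K\geq2n$.

\emph{Step 2: cutting the orbit.} Choose $C_2$ with $\nu\{\varphi>C_2\}\leq10^{-5}$. By \eqref{e:avg}, some $t\in[n,1.005n]$ satisfies $\mathbb P\{\varphi\circ f^t>C_2\}\leq1/200$. Round $t$ down to a multiple $t_*$ of $\ell$. Since $(\varphi\circ f)\,|\det Df|=\varphi$, we have $\varphi\circ f^{t_*}\leq2^{O(\ell)}$ outside the same event.

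Let $\Gamma$ be the set where this bound holds, $\kappa_{[0,2n)}\leq K$, and the orbit stays farther than $K^{-4}$ from the bounding spheres during $[0,2n)$. The last condition fails with probability $O(nK^{-4})$. So $\mathbb P(\Gamma)\geq49/50$.

Apply Proposition \ref{p:cut} to $f^{t_*}\Gamma$, with $t_*$ as the origin of time. We take for $F_-$ and $F_+$ the decoded itineraries on $[0,t_*)$ and $[t_*,2n)$. On $f^{t_*}\Gamma$, the measure $f_*^{t_*}\mathbb P$ has density at most $2n\,2^{O(\ell)}=2^{o(c)}$.

Let $V'$ be the decoded itinerary on $[n,t_*)$. It takes at most $2^{m/50}$ values, and we have $F_-=(V_1,V')$ and $V_2=(V',F_+)$. Split each $p_l$ according to the value of $V'$. This turns each product law of $(F_-,F_+)$ into a convex combination of product laws of $(V_1,V_2)$. We obtain
\begin{equation}\label{e:dom}
\mathbb P(\Gamma,\,V_1=v_1,\,V_2=v_2)\leq2^{o(c)}\sum_l\theta_l\,p_l'(v_1)\,q_l'(v_2),
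\end{equation}
where $\theta$, $p'_l$ and $q'_l$ are probability vectors. The number of terms is $O(K^{6d}2^{m/50})$, hence at most $2^{m/20}$.

\emph{Step 3: passing to the true words.} Define probability vectors on $\W_j$ by
\[
\tilde p_l(u)=\sum_vp'_l(v)\,\mathbb P(U_1=u|V_1=v),\qquad\tilde q_l(u)=\sum_vq'_l(v)\,\mathbb P(U_2=u|V_2=v),
\]
with any choice of conditional law when $v$ has probability zero. We discard three sets of quadruples $(u_1,u_2,v_1,v_2)$.
\begin{itemize}
\item Those with $\mathbb P(\Gamma|v_1,v_2)<1/2$. They have probability at most $1/25$.
\item Those with $\mathbb P(u_1,u_2|v_1,v_2)>2^{c/4}\,\mathbb P(u_1|v_1)\,\mathbb P(u_2|v_2)$. The logarithm of the ratio of the joint conditional law to the product has mean $\Delta_j$, and its negative part has mean at most $1$. By \eqref{e:scale}, they have probability at most $1/20$.
\item Those with $\tilde p_l(u_1)>2^{-0.9m}$ or $\tilde q_l(u_2)>2^{-0.9m}$ for some $l$. This concerns at most $2^{0.95m}$ words on each side. Since $U_1$ and $U_2$ are uniform, they have probability $o(1)$.
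\end{itemize}
The remaining quadruples have probability at least $1/2$.

Let $\bar p_l,\bar q_l$ be $\tilde p_l,\tilde q_l$ with the entries above $2^{-0.9m}$ replaced by zero. Their $\ell^2$ norms are at most $2^{-0.45m}$. We always have $U_1U_2\in\W_{j+1}$. So \eqref{e:dom} and Proposition \ref{p:mix} give
\[
\frac12\leq2^{c/4+o(c)}\sum_l\theta_l\sum_{u_1u_2\in\W_{j+1}}\bar p_l(u_1)\,\bar q_l(u_2)\leq2^{c/4+o(c)}\big(2^{-c}+2^{(m+c)/2-0.9m}\big).
\]
By \eqref{e:sizes} the right side tends to $0$. This contradiction finishes the proof.
\end{proof}

\section{Smooth models of deterministic $[T,T^{-1}]$ systems}\label{s:C}
\begin{proof}[Proof of Theorem \ref{C}]
The cocycle $\tau$ is ergodic over every irrational rotation \cite{CK}. Hence its ergodic sums almost surely take every integer value, and $R_\alpha\rtimes_\tau T$ is ergodic whenever $T$ is (see \cite{CV}). By Krieger's generator theorem, $T$ has a finite generator $\eta$. The product of $\eta$ with the partition of $\T$ into two halves is then a generator of the skew product. The resulting subshift satisfies $p(n)\leq2n\,|\eta|^{r_n}$, where $r_n$ is the largest number of values taken by the first $n$ ergodic sums of $\tau$.

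Let $q_k$ be the denominators of the convergents of $\alpha$. By the Denjoy--Koksma inequality, ergodic sums of length $q_k$ are bounded by $4$. Decomposing an arbitrary length greedily into denominators, we find
\[
r_n\leq1+8\sum_{k\,:\,q_k\leq n}\frac{\min(n,q_{k+1})}{q_k}.
\]
Therefore
\[
\sum_n\frac{r_n}{n^2}=O\Big(\sum_k\frac{1+\log q_{k+1}}{q_k}\Big)<\infty,
\]
and Theorem \ref{A} applies.
\end{proof}

Our construction gives no regularity for the invariant density, and the contraction in Proposition \ref{p:cubes} makes essential use of this freedom. Theorem \ref{B} applies in particular to smooth densities, but we do not know whether the threshold is the same for them.

\begin{question}
Does every system as in Theorem \ref{A} have a smooth model with a smooth positive density?
\end{question}

\end{document}
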